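\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}{Remark}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\SAut}{\operatorname{SAut}}
\newcommand{\tr}{\operatorname{tr}}

\title{\bf A Thoma theorem for automorphism groups of free groups. Characters and unitary representations of exponential dimension.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F_n$ be the free group of rank $n$. The union $A_\infty$ of the groups $\Aut(F_n)$ contains the infinite symmetric group $\mathfrak S_\infty$. We classify the indecomposable characters of $A_\infty$ whose restriction to $\mathfrak S_\infty$ is not regular. Up to a sign, they correspond to pairs $(K,\omega)$, where $K$ is a finite group and $\omega$ is a one-dimensional character of $K$. We also prove an exact counterpart in finite rank: for every $C$ and all sufficiently large $n$ we list the irreducible unitary representations of $\SAut(F_n)$ of dimension at most $C^n$. It follows that, for large $n$, every subgroup of index at most $C^n$ in $\Aut(F_n)$ is a congruence subgroup, and that the least index of a proper subgroup of $\SAut(F_n)$ is $2^n-1$.
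\end{abstract}

\tableofcontents

\section{Introduction}

The irreducible unitary representations of an infinite discrete group can rarely be listed. The usual substitute is the class of finite factor representations or, equivalently, of indecomposable characters. If the group is the union of an increasing chain, one also asks which irreducible representations of the terms of the chain approximate these characters.

For the infinite symmetric group $\mathfrak S_\infty$ both questions have classical answers. Thoma \cite{Th} described the indecomposable characters by two sequences of parameters $\{\alpha_i\}$, $\{\beta_i\}$. Vershik and Kerov \cite{VK} obtained them as limits of characters of the finite symmetric groups. Olshanski \cite{Ol} and Okounkov \cite{Ok} recovered the parameters from the weak limits of the transpositions $(k\;l)$ as $l\to\infty$.

Spectral projections of these limits lead to the symmetric inverse semigroup $R_\infty$, which arises from $\mathfrak S_\infty$ by adjoining commuting idempotents $\epsilon_{\{k\}}$. Its characters were found by Vershik and Nikitin \cite{VN} and by Nessonov \cite{Ne}. Dudko and Nessonov \cite{DN} classified its $\mathfrak S_\infty$-invariant semifinite factor states. In these results the new generators single out one Thoma parameter. This suggests a general question. When $\mathfrak S_\infty$ is enlarged by new generators, which Thoma parameters survive, and what further data appear?

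In this paper we adjoin the Nielsen moves $x_j\mapsto x_jx_i$ and the inversions of a free basis $x_1,x_2,\dots$, and so obtain $A_\infty=\bigcup_n\Aut(F_n)$. The weak limits of the moves $x_j\mapsto x_jw$ turn out to be commuting projections $T_w$, indexed by all words $w$. Those indexed by letters play the role of the $\epsilon_{\{k\}}$, and the whole family encodes a group. Our first main result is that a nonregular Thoma character extends to $A_\infty$ only if its nonzero parameters are $m$ copies of $1/m$. Its indecomposable extensions correspond to the groups of order $m$ equipped with a one-dimensional character.

Our second main result is an exact statement about $\Aut(F_n)$ itself. The same finite groups account for \emph{all} unitary representations whose dimension is at most exponential in $n$. This has consequences for two problems on subgroups of finite index. The congruence subgroup problem asks whether each such subgroup contains the kernel of the action on some finite characteristic quotient of $F_n$. The answer is positive for $n=2$ \cite{As,BER} and, to our knowledge, unknown for $n\geq3$. We give a positive answer for all subgroups of index at most $C^n$, once $n$ is large in terms of $C$. The other problem is to find the smallest set on which $\SAut(F_n)$ acts nontrivially. Baumeister, Kielak and Pierro \cite{BKP} proved an exponential lower bound. We find the exact value for large $n$.

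Let us indicate the closest earlier work. Characters of $GL(\infty,\mathbb F_q)$ were classified by Skudlarek \cite{Sk}; see \cite{DM} for an account of other classification results. Neretin \cite{Ner} studied representations of the automorphism group of $F_\infty$ in functions on powers of a compact group. The classifications of linear representations of $\Aut(F_n)$ and $\operatorname{Out}(F_n)$ in \cite{PR,Ki} cover dimensions that are linear or quadratic in $n$. Small representations of finite linear groups are described in \cite{GH,GLT}, and our use of maximal constituents is modelled on Howe's notion of rank. We rely on the Kazhdan constants obtained by Kaluba, Kielak and Nowak \cite{KKN}. Our spectral gap lemma uses a quadratic operator inequality in the spirit of \cite{Oz,KKN}. The description of intertwiners by subgroups of $K'\times K$ is familiar from Knop's tensor categories \cite{Kn}.

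Section \ref{s:prel} fixes the notation, and Section \ref{s:main} states the results. Section \ref{s:fixed} shows how a suitable fixed vector produces a finite group model. Section \ref{s:char} treats characters, and Section \ref{s:exp} treats representations of exponential dimension. In Section \ref{s:real} we decompose the models and complete the proofs. The notation is collected in Section \ref{s:not}.

\section{Preliminaries}\label{s:prel}

\subsection{Nielsen moves and their relations.}

Let $F$ be the free group on $x_1,x_2,\dots$. For $I\subset\mathbb N$ let $F_I=\langle x_i:i\in I\rangle$. We write $[n]=\{1,\dots,n\}$ and $F_n=F_{[n]}$. For finite $I$ put $A_I=\Aut(F_I)$, acting trivially on the other letters. Let $G_I=\SAut(F_I)$ be the kernel of the determinant of the action on the abelianization. The groups $A_n$, $G_n$ and their unions $A_\infty$, $G_\infty$ are defined accordingly. Permutations of the letters give $\mathfrak S_\infty\subset A_\infty$, and the even ones lie in $G_\infty$.

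A word \emph{omits} $j$ if it lies in $F_{\mathbb N\setminus\{j\}}$. For such a word $w$ define automorphisms that change only $x_j$:
\[
\lambda_j(w):x_j\mapsto w^{-1}x_j,\qquad \rho_j(w):x_j\mapsto x_jw,\qquad \gamma_j(w)=\lambda_j(w)\rho_j(w).
\]
The maps $\lambda_j$ and $\rho_j$ are homomorphisms with commuting images. The \emph{Nielsen moves} are $\lambda_j(x_i^{\pm1})$ and $\rho_j(x_i^{\pm1})$. Those with $i,j\in I$ generate $G_I$ (see \cite{Ge}).

The following relations are checked on the letters. If $\phi$ fixes $x_j$ and preserves $F_{\mathbb N\setminus\{j\}}$, then
\begin{equation}\label{R1}
\phi\rho_j(w)\phi^{-1}=\rho_j(\phi(w)),\qquad \phi\lambda_j(w)\phi^{-1}=\lambda_j(\phi(w)).
\end{equation}
In particular, moves at $i$ and at $j$ commute if their words omit both $i$ and $j$. If $w$ omits $i$ and $j$, then
\begin{equation}\label{R2}
\begin{split}
\rho_i(x_j)^{-1}\rho_j(w)\rho_i(x_j)&=\rho_i(w)\rho_j(w),\\
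\lambda_i(x_j)^{-1}\rho_j(w)\lambda_i(x_j)&=\lambda_i(w)\rho_j(w).
\end{split}
\end{equation}
For such $w$, the element $\nu_{ij}\in G_{\{i,j\}}$ given by $x_i\mapsto x_j$, $x_j\mapsto x_i^{-1}$ conjugates $\lambda_i(w),\rho_i(w)$ to $\lambda_j(w),\rho_j(w)$. Its square conjugates $\rho_j(w)$ to $\lambda_j(w)$.

\subsection{Representations attached to finite groups.}

Let $K$ be a finite group. We identify $b\in K^n$ with the homomorphism $F_n\to K$, $x_i\mapsto b_i$, and put $\phi b=b\circ\phi^{-1}$. Thus $\rho_j(w)$ replaces $b_j$ by $b_j\,b(w)^{-1}$, and $\lambda_j(w)$ replaces it by $b(w)\,b_j$.

\begin{Lm}\label{trans}
If $n\geq3\log_2|K|$, then $G_n$ is transitive on the generating tuples in $K^n$.
\end{Lm}
\begin{proof}
A generating tuple has a generating subtuple of length at most $\log_2|K|$, and the moves $\rho_j(w)$ change the remaining entries arbitrarily. Given $b$ and $b'$, fix such subtuples, and write generators of $K$ into a third set of positions of $b$, disjoint from both. Use them to make all other entries equal to those of $b'$. Then correct the third set.
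\end{proof}

The determinant of the abelianized Fox Jacobian $(\partial\phi(x_i)/\partial x_j)$ is a unit of $\mathbb Z[F^{ab}]$. Write it as $\pm\delta(\phi)^{-1}$ with $\delta(\phi)\in F^{ab}$. This gives a well-known crossed homomorphism (see \cite{Sa}):
\[
\delta(\phi\psi)=\delta(\phi)\,\phi(\delta(\psi)),\qquad \delta(\rho_j(w))=1,\qquad \delta(\lambda_j(w))=w .
\]
It is trivial on permutations. By a \emph{pair} $(K,\omega)$ we mean a finite group with a homomorphism $\omega:K\to\mathbb T$. A pair defines a unitary representation of $A_n$ in $\ell^2(K^n)$:
\begin{equation}\label{Pi}
\Pi^{(n)}_{K,\omega}(\phi)\,e_b=\omega\big((\phi b)(\delta(\phi))\big)\,e_{\phi b}.
\end{equation}
Its normalized character
\begin{equation}\label{chi}
\chi_{K,\omega}(\phi)=|K|^{-n}\sum_{b\in K^n:\ \phi b=b}\omega\big(b(\delta(\phi))\big)
\end{equation}
does not depend on the choice of $n$ with $\phi\in A_n$. The group $\Aut(K,\omega)$ of automorphisms of $K$ preserving $\omega$ acts on $\ell^2(K^n)$ and commutes with $\Pi^{(n)}_{K,\omega}$.

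\subsection{Characters and multiplicativity.}

Let $\Gamma$ be $A_\infty$ or $G_\infty$. A \emph{character} is a central positive definite function $\chi$ on $\Gamma$ with $\chi(e)=1$. If $\pi$ is its GNS representation, then $\chi=\tau\circ\pi$ for a faithful normal trace $\tau$ on $\pi(\Gamma)''$. The character is \emph{indecomposable} if it is an extreme point of the set of characters or, equivalently, if $\pi(\Gamma)''$ is a factor. Thoma's criterion holds with the usual proof.

\begin{Lm}\label{mult}
A character $\chi$ of $\Gamma$ is indecomposable if and only if $\chi(\phi\psi)=\chi(\phi)\chi(\psi)$ for all $\phi\in\Gamma\cap A_I$ and $\psi\in\Gamma\cap A_J$ with $I\cap J=\emptyset$.
\end{Lm}
\begin{proof}
Let $\phi_k$ be a conjugate of $\phi$ by an even permutation moving $I$ beyond $k$. Every weak limit point $Y$ of $\pi(\phi_k)$ is central. If $\pi(\Gamma)''$ is a factor, then $Y=\chi(\phi)$. Since $\chi(\phi_k\psi)=\chi(\phi\psi)$ for large $k$, multiplicativity follows. Conversely, multiplicativity gives $\tau(Y\pi(\psi))=\chi(\phi)\chi(\psi)$ for every $\psi\in\Gamma$, so $Y=\chi(\phi)$. For central $z$ we get $\tau(z\pi(\phi))=\tau(z\pi(\phi_k))\to\tau(z)\chi(\phi)$. Hence $z$ is a scalar.
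\end{proof}

\subsection{Kazhdan constants.}

The explicit estimates of \cite{KKN} show that the Kazhdan constant of $G_n$ with respect to the Nielsen moves is at least a constant multiple of $n^{-1/2}$. We use this in the following form.

\begin{Th}[\cite{KKN}]\label{KKN}
There is an absolute constant $c$ such that, for all sufficiently large $n$, every vector $u$ in a unitary representation $\pi$ of $G_n$ lies within distance $c\sqrt n\,\max_s\|\pi(s)u-u\|$ of the subspace of fixed vectors. Here $s$ runs over the Nielsen moves in $G_n$.
\end{Th}

\section{The main results}\label{s:main}

\subsection{Characters of $A_\infty$.}

\begin{Th}\label{main1}
\begin{itemize}
\item[\rm(a)] The indecomposable characters of $G_\infty$ that do not vanish at $\rho_1(x_2)$ are exactly the functions $\chi_{K,\omega}$.
\item[\rm(b)] The indecomposable characters of $A_\infty$ whose restriction to $\mathfrak S_\infty$ is not the regular character are exactly the functions $\chi_{K,\omega}$ and $\det\cdot\,\chi_{K,\omega}$.
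\item[\rm(c)] In both cases the character determines the pair $(K,\omega)$ up to isomorphism.
\end{itemize}
\end{Th}

The value of $\chi_{K,\omega}$ on a cycle of length $p$ is $|K|^{1-p}$. So its Thoma parameters are $\alpha_1=\dots=\alpha_{|K|}=1/|K|$. Multiplication by $\det$ turns them into $\beta$'s.

\begin{Rem}
We do not list the remaining characters. Such a list would have to contain all varieties of groups. Indeed, let $R\neq F$ be a verbal subgroup. The indicator of the group of automorphisms acting trivially on $F/R$ is an indecomposable character by Lemma \ref{mult}. It vanishes at $\rho_1(x_2)$, and its values at the $\rho_j(w)$ determine $R$. Proposition \ref{random} gives a structural statement valid for all characters.
\end{Rem}

\subsection{Representations of exponential dimension.}

\begin{Th}\label{main2}
For every $C\geq1$ there is $n_0(C)$ with the following property. If $n\geq n_0(C)$, then the irreducible unitary representations of $G_n=\SAut(F_n)$ of dimension at most $C^n$ correspond bijectively, up to equivalence, to the isomorphism classes of triples $(K,\omega,\vartheta)$, where $(K,\omega)$ is a pair with $|K|\leq C$ and $\vartheta$ is an irreducible representation of $\Aut(K,\omega)$.

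The representation $\pi^{(n)}_{K,\omega,\vartheta}$ attached to a triple is contained in $\Pi^{(n)}_{K,\omega}$. For a fixed triple and fixed $\phi\in G_\infty$, as $n\to\infty$,
\begin{equation}\label{asym}
\tr\pi^{(n)}_{K,\omega,\vartheta}(\phi)=\frac{\dim\vartheta}{|\Aut(K,\omega)|}\,|K|^n\,\big(\chi_{K,\omega}(\phi)+o(1)\big).
\end{equation}
\end{Th}

The representations are not assumed to have finite image; this is part of the conclusion. We do not estimate $n_0(C)$.

\begin{Co}\label{main3}
\begin{itemize}
\item[\rm(a)] If $n\geq n_0(C)$, then every subgroup of index at most $C^n$ in $\Aut(F_n)$ is a congruence subgroup.
\item[\rm(b)] For all sufficiently large $n$, the least dimension of a nontrivial unitary representation of $\SAut(F_n)$ is $2^n-2$, and the least index of a proper subgroup is $2^n-1$.
\end{itemize}
\end{Co}

\section{Vectors fixed by relative Nielsen moves}\label{s:fixed}

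In this section $K$ is a finite group and $\pi$ is an arbitrary unitary representation of $G_n$.

\begin{Def}
For $b\in K^n$ let $W(b)$ be the space of vectors fixed by $\pi(\lambda_j(w))$ and $\pi(\rho_j(w))$ for all $j\in[n]$ and all $w\in\ker b$ omitting $j$.
\end{Def}

The restrictions of $\pi(\rho_j(w))$ and $\pi(\lambda_j(w))$ to $W(b)$ depend only on $j$ and $b(w)$. We use this freedom in the choice of words repeatedly.

\begin{Lm}\label{cov}
If at least four entries of $b$ equal $1$, then $\pi(s)W(b)\subset W(sb)$ for every Nielsen move $s$.
\end{Lm}
\begin{proof}
Let $s=\rho_i(x_l^{\pm1})$; the case of $\lambda_i$ is the same. Take $v\in W(b)$. Let $t$ be $\rho_j(w)$ or $\lambda_j(w)$, where $w\in\ker(sb)=s(\ker b)$ omits $j$. We must show that $t$ fixes $\pi(s)v$.

If $j\notin\{i,l\}$, then by \eqref{R1} $s^{-1}ts$ is the move of the same kind with the word $s^{-1}(w)\in\ker b$. If $j=i$, then $w\in\ker b$, and $s^{-1}ts$ is a move at $i$ whose word is conjugate to $w$. In both cases $s^{-1}ts$ fixes $v$.

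Let $j=l$. Choose distinct $p,p'\notin\{i,l\}$ with $b_p=b_{p'}=1$, and put $F^0=F_{[n]\setminus\{l,p,p'\}}$. The elements of $\ker(sb)$ that omit $l$ form a group generated by $F^0\cap\ker(sb)$ and the $F^0$-conjugates of $x_p$ and $x_{p'}$. So we may assume that $w$ omits $p$. By \eqref{R2}, $t$ lies in the group generated by $\rho_p(w)$ and $t_0$, where $t_0$ is $\rho_l(x_p)$ or $\lambda_l(x_p)$. The move $\rho_p(w)$ fixes $\pi(s)v$ by the first case. Finally, $t_0$ fixes $v$, and $t_0st_0^{-1}=\rho_i(u)$ with $b(u)=b_l^{\pm1}$. Therefore $\pi(t_0s)v=\pi(\rho_i(u))v=\pi(s)v$.
\end{proof}

Consequently, if four entries of $b$ outside the position $j$ equal $1$, then $\pi(\rho_j(w))$ maps $W(b)$ onto $W(\rho_j(w)b)$. The same holds for $\lambda_j(w)$.

Put $S_1=[\lfloor n/2\rfloor]$ and $S_2=[n]\setminus S_1$. Call $b\in K^n$ \emph{rich} if every element of $K$ occurs at least five times in each of the two halves $b|_{S_1}$, $b|_{S_2}$. For fixed $K$, the proportion of tuples that are not rich is exponentially small in $n$.

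\begin{Prop}\label{transport}
Let $a$ be a rich tuple. There are unitaries $V_b:W(a)\to W(b)$, indexed by the rich tuples, and a unitary representation $\Omega$ of $K^{ab}$ in $W(a)$, such that
\begin{equation}\label{tr}
\pi(s)V_b=V_{sb}\,\Omega\big((sb)(\delta(s))\big)
\end{equation}
whenever $s$ is a Nielsen move and $b$, $sb$ are rich. Each $V_b$ is the restriction of some $\pi(\psi)$ with $\psi a=b$. Each $\Omega(g)$ is the restriction of some $\pi(\psi)$ with $\psi a=a$.
\end{Prop}
\begin{proof}
Let $b^\circ$ be the rich tuple that agrees with $a$ on $S_1$ and with $b$ on $S_2$. Choose
\[
\phi_2=\prod_{j\in S_2}\rho_j(w_j),\quad w_j\in F_{S_1},\qquad\qquad \phi_1=\prod_{j\in S_1}\rho_j(w_j),\quad w_j\in F_{S_2},
\]
with $\phi_2a=b^\circ$ and $\phi_1b^\circ=b$. Put $V_b=\pi(\phi_1\phi_2)|_{W(a)}$. By Lemma \ref{cov} it is a unitary onto $W(b)$. The factors within each product commute, so any one of them may be applied first. Hence $V_b$ does not depend on the choice of the words.

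We claim that
\begin{equation}\label{trrho}
\pi(\rho_j(w))V_b=V_{b'}\quad\text{if $b$ and $b'=\rho_j(w)b$ are rich.}
\end{equation}
If $j\in S_1$, replace $w$ by a word in $F_{S_2}$ with the same value and absorb $\rho_j(w)$ into $\phi_1$. If $j\in S_2$, choose $w$ and all the words of $\phi_1$ in $F_{S_2\setminus\{j\}}$. Then $\rho_j(w)$ commutes with $\phi_1$. On $W(b^\circ)$ we may replace $w$ by a word in $F_{S_1}$ and absorb the move into $\phi_2$. This proves \eqref{trrho}.

Let $b$ be rich and $b_j=1$. Then $\gamma_j(w)$ fixes $b$ and preserves $W(b)$. For $g=b(w)$ put $\Omega_{b,j}(g)=V_b^{-1}\pi(\gamma_j(w))V_b$. This is a representation of $K$. Suppose also that $b_i=1$, $i\neq j$, and choose the words to omit $i$ and $j$. The element $\nu_{ij}$ is a product of Nielsen moves in $x_i,x_j$, so it acts trivially on $W(b)$. It conjugates $\gamma_i(w)$ to $\gamma_j(w)$, whence $\Omega_{b,i}=\Omega_{b,j}=:\Omega_b$. Since $\gamma_i(w)$ commutes with $\gamma_j(w')$, the image of $\Omega_b$ is abelian.

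Take $j\in S_1$ with $a_j=1$, and choose $w$ and the words of $\phi_2$ in $F_{S_1\setminus\{j\}}$. Then $\gamma_j(w)$ commutes with $\phi_2$, so $\Omega_{b^\circ}=\Omega_a$. The same argument in the other half gives $\Omega_b=\Omega_{b^\circ}$. Put $\Omega=\Omega_a$.

It remains to treat $\lambda_j(w)$. Let $b$ and $b'=\lambda_j(w)b$ be rich, and put $g=b(w)$. If $g=1$, there is nothing to prove. Otherwise $b_j\neq b'_j$, so the tuple $b''$ obtained by replacing the $j$-th entry with $1$ is rich too. Write $b=\rho_j(u)b''$. Since $\lambda_j(w)\rho_j(u)=\rho_j(uw^{-1})\gamma_j(w)$, relation \eqref{trrho} gives
\[
\pi(\lambda_j(w))V_b=\pi(\rho_j(uw^{-1}))V_{b''}\,\Omega(g)=V_{b'}\,\Omega(g).\qedhere
\]
\end{proof}

\begin{Co}\label{embed}
Fix $K$ and $k$, and let $n$ be sufficiently large. Let $\pi$ be an irreducible finite-dimensional unitary representation of $G_n$. Suppose that $W(b)\neq0$ for some generating tuple $b\in K^n$ with at most $k$ entries different from $1$. Then $\pi$ is contained in $\Pi=\Pi^{(n)}_{K,\omega}$ for some $\omega$.
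\end{Co}
\begin{proof}
Changing a bounded number of trivial entries of $b$ and using Lemma \ref{cov}, we find a rich $a$ with $W(a)\neq0$. Take a unit vector $v\in W(a)$ with $\Omega(g)v=\omega(g)v$ for all $g$. Define an operator $\Phi$ on $\ell^2(K^n)$ by $\Phi e_{b'}=V_{b'}v$ for rich $b'$, and $\Phi e_{b'}=0$ otherwise. The square of its Hilbert--Schmidt norm is the number of rich tuples. By \eqref{Pi} and \eqref{tr}, for each Nielsen move $s$ the number $\|\pi(s)\Phi\,\Pi(s)^{-1}-\Phi\|_2^2$ is at most twice the number of tuples that are not rich. The ratio of these numbers is exponentially small. Theorem \ref{KKN}, applied in the space of operators, yields a nonzero intertwiner.
\end{proof}

\section{Properties of the characters of $A_\infty$}\label{s:char}

Let $\chi=\tau\circ\pi$ be a character of $\Gamma$, where $\Gamma$ is $A_\infty$ or $G_\infty$.

\subsection{Asymptotic operators $T_w$.}

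\begin{Lm}\label{T}
For each $w\in F$ the weak limit $T_w=\lim_{j\to\infty}\pi(\rho_j(w))$ exists. The $T_w$ are commuting orthogonal projections with the following properties.
\begin{itemize}
\item[\rm(a)] $\pi(\phi)T_w\pi(\phi)^*=T_{\phi(w)}$ for $\phi\in\Gamma$, and $T_{u^{-1}wu}=T_w$ for $u\in F$.
\item[\rm(b)] $\pi(\rho_j(w))T_w=\pi(\lambda_j(w))T_w=T_w$ whenever $w$ omits $j$.
\item[\rm(c)] $\tau(P\pi(\phi))=\tau(P\,T_{w\phi(w)^{-1}}\,\pi(\phi))$ for every $P$ in the von Neumann algebra generated by all the $T_u$.
\end{itemize}
\end{Lm}
\begin{proof}
Conjugation by even permutations shows that $\chi(\psi\rho_{j_1}(w_1)\cdots\rho_{j_p}(w_p))$ has the same value for all sufficiently large distinct $j_1,\dots,j_p$. Hence the limits exist, and for such indices
\begin{equation}\label{prod}
\tau\big(\pi(\psi)T_{w_1}\cdots T_{w_p}\big)=\chi\big(\psi\rho_{j_1}(w_1)\cdots\rho_{j_p}(w_p)\big).
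\end{equation}
So the $T_w$ commute, and \eqref{R2} gives $T_w^2=T_w$. An idempotent of norm at most $1$ is an orthogonal projection.

The first part of (a) follows from \eqref{R1}. For the second part, conjugation by $\rho_j(u)$ gives
\[
\tau(T_wT_{u^{-1}wu})=\chi\big(\rho_i(w)\rho_j(u^{-1}wu)\big)=\chi\big(\rho_i(w)\rho_j(w)\big)=\tau(T_w).
\]
Thus $T_w\leq T_{u^{-1}wu}$, and equality holds by symmetry.

By \eqref{prod} and \eqref{R2}, both $\tau(\pi(\rho_j(w))T_w)$ and $\tau(\pi(\lambda_j(w))T_w)$ equal $\tau(T_w)$. Since $\tau$ is faithful, this proves (b).

In (c) we may assume that $P$ is a polynomial in the $T_u$. For large $j$ it commutes with $\pi(\rho_j(w))$ by (a), and $\rho_j(w)\phi\rho_j(w)^{-1}=\rho_j(w\phi(w)^{-1})\phi$. Apply the trace property and let $j\to\infty$.
\end{proof}

\begin{Prop}\label{random}
There is a random normal subgroup $N$ of $F$, with $\Gamma$-invariant law, such that the joint distribution of the $T_w$ under $\tau$ is that of the events $\{w\in N\}$. If $P_\phi$ is the projection of the event that $\phi(w)N=wN$ for all $w$, then $\chi(\phi)=\tau(P_\phi\pi(\phi))$.
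\end{Prop}
\begin{proof}
The operator function $w\mapsto T_w$ is positive definite, being a weak limit of representations of $F_k$ on each $F_k$. So almost every point of the joint spectrum is a positive definite function with values $0,1$ that equals $1$ at the identity. Such a function is the indicator of a subgroup. Normality and invariance follow from Lemma \ref{T}(a). For $\phi\in A_n$, apply Lemma \ref{T}(c) successively to $w=x_1,\dots,x_n$.
\end{proof}

\subsection{The proof of Theorem \ref{main1}(a) and (b).}

The functions $\chi_{K,\omega}$ are multiplicative by \eqref{chi}, hence indecomposable. They equal $1/|K|$ at $\rho_1(x_2)$ and at $(1\;2)$.

Let $\chi$ be an indecomposable character of $G_\infty$ with $t=\chi(\rho_1(x_2))=\tau(T_{x_2})\neq0$. By \eqref{prod} and Lemma \ref{mult}, the event $\{x_j\in N\}$ has probability $t$ and is independent of $N\cap F_{j-1}$. Applying $\lambda_j(w)$, we see that the same holds for $\{x_j\in wN\}$, for each $w\in F_{j-1}$. Distinct cosets give disjoint events. Hence the image of $F_{j-1}$ in $F/N$ has at most $1/t$ elements, and $F/N$ is finite almost surely. For fixed $w$ the events $\{x_j\in wN\}$, with $j$ large, are independent. By the law of large numbers, almost surely each element of $F/N$ occurs in the sequence $(x_jN)$ with frequency $t$. So $m=1/t$ is an integer, and $|F/N|=m$.

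Let $K$ run over the groups of order $m$. For a generating tuple $b\in K^n$ let $P_b$ be the projection of the event $\{N\cap F_n=\ker b\}$. Each kernel comes from $|\Aut K|$ tuples. By Lemma \ref{T}, the range of $P_b$ lies in $W(b)$, and $\pi(\psi)P_b\pi(\psi)^*=P_{\psi b}$ for $\psi\in G_n$.

For each large $n$ and each $K$ fix a rich tuple $a=a_K$, and apply Proposition \ref{transport}. The operators $\Omega(g)$ commute with $P_a$. Therefore
\[
\tau(\Omega(g)P_a)=\sum_\omega\mu_{K,\omega}\,\omega(g),\qquad \mu_{K,\omega}\geq0,\qquad \sum_\omega\mu_{K,\omega}=\tau(P_a).
\]
All rich $b$ have $\tau(P_b)=\tau(P_a)$. By the statement on frequencies, the numbers $c^{(n)}_{K,\omega}=m^n\mu_{K,\omega}/|\Aut K|$ have sum $1+o(1)$.

Now fix $\phi\in G_\infty$, a product of $\ell$ Nielsen moves. Call $b$ \emph{very rich} if each half contains each element of $K$ at least $5+\ell$ times. The corresponding events have total probability $1-o(1)$. If $\phi b\neq b$, then $\tau(P_b\pi(\phi))=0$ by Lemma \ref{T}(c). If $b$ is very rich and $\phi b=b$, then \eqref{tr} can be applied $\ell$ times, and it gives $\pi(\phi)V_b=V_b\,\Omega(b(\delta(\phi)))$. Hence
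\[
\tau(P_b\pi(\phi))=\sum_\omega\mu_{K,\omega}\,\omega\big(b(\delta(\phi))\big).
\]
Only $o(m^n)$ tuples are not very rich. Summing over $b$ and $K$, we obtain
\[
\chi(\phi)=\sum_{K,\omega}c^{(n)}_{K,\omega}\,\chi_{K,\omega}(\phi)+o(1).
\]
The coefficients do not depend on $\phi$. Passing to a subsequence, we see that $\chi$ is a convex combination of finitely many $\chi_{K,\omega}$. Being extreme, it is one of them. This proves (a).

Let $\chi$ be an indecomposable character of $A_\infty$ with $\chi(s)\neq0$ for a permutation $s$ that moves some $x_i$. By Proposition \ref{random},
\[
0<|\chi(s)|\leq\tau(T_{x_is(x_i)^{-1}})=\chi(\rho_1(x_2)).
\]
The restriction of $\chi$ to $G_\infty$ is multiplicative, so it equals some $\chi_{K,\omega}$. Then $\chi((1\;2))^2=\chi((1\;2)(3\;4))=|K|^{-2}$. After multiplying $\chi$ by $\det$ if necessary, we have $\chi((1\;2))=1/|K|$. If $\det\phi=-1$ and $j$ is large, then
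\[
\chi(\phi)/|K|=\chi\big(\phi\,(j\;\,j+1)\big)=\chi_{K,\omega}\big(\phi\,(j\;\,j+1)\big)=\chi_{K,\omega}(\phi)/|K|.
\]
This proves (b). Part (c) is proved in Section \ref{s:real}. \qed

\begin{Rem}
For $\chi=\chi_{K,\omega}$, formula \eqref{prod} gives $T_{x_1}T_{x_2}\pi((1\;2))=T_{x_1}T_{x_2}$. So $\epsilon_{\{k\}}\mapsto T_{x_k}$ extends $\pi|_{\mathfrak S_\infty}$ to $R_\infty$. The resulting character of $R_\infty$ is the one from \cite{VN,Ne} whose distinguished Thoma parameter is $1/|K|$.
\end{Rem}

\section{Representations of exponential dimension}\label{s:exp}

Throughout this section $C\geq1$ is fixed, and $\pi$ is a unitary representation of $G_n$ in a space $H$ with $0<\dim H\leq C^n$. We omit $\pi$ from the notation for operators. A \emph{constituent} is an irreducible subrepresentation. Our aim is to produce the vector required in Corollary \ref{embed}. We first show that the moves $\rho_j(w)$ act through finite groups of bounded order, and then we study a constituent for which this order is largest.

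\subsection{A consequence of the dimension bound.}

Fix $k\leq n/2$, and put $S=[n]\setminus[k]$ and $r=n-k$. Extend $\rho_j$, $j\in S$, linearly to $\mathbb C[F_k]$, and put $\bar\rho=r^{-1}\sum_{j\in S}\rho_j$. Let
\[
D=2eC^2,\qquad M_0=\lceil2D^2\rceil .
\]

\begin{Lm}\label{entropy}
For any $w_1,\dots,w_{M_0}\in F_k$ we have $\sum_{p\neq q}\bar\rho(w_p^{-1}w_q)^*\,\bar\rho(w_p^{-1}w_q)\geq 1$.
\end{Lm}
\begin{proof}
It suffices to check this in each constituent $\bigotimes_{j\in S}\sigma_j$ of the group $\prod_{j\in S}\rho_j(F_k)$. Let $r_\sigma$ be the number of $j$ with $\sigma_j\cong\sigma$. All even rearrangements of the factors also occur in $H$. Therefore
\[
\frac12\,\frac{r!}{\prod_\sigma r_\sigma!}\prod_j\dim\sigma_j\leq C^{2r}.
\]
Since $r!\geq(r/e)^r$ and $r_\sigma!\leq r_\sigma^{r_\sigma}$, this gives $\prod_\sigma(r\dim\sigma/r_\sigma)^{r_\sigma}\leq D^r$. Hence some $\sigma$, of dimension $d$ say, has $r_\sigma/r\geq d/D$. In particular $d\leq D$.

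For a unit vector $\eta$ in the constituent consider the matrix $\Theta_{pq}=(\bar\rho(w_p^{-1}w_q)\eta,\eta)$. It is the average over $j$ of positive semidefinite matrices with unit diagonal. The terms with $\sigma_j\cong\sigma$ contribute a matrix of the form $\tr(\varrho\,\sigma(w_p)^*\sigma(w_q))$ with $\varrho\geq0$. It has rank at most $d^2$ and trace at least $M_0d/D$. So $\|\Theta\|\geq M_0/(dD)\geq2$. The diagonal of $\Theta$ consists of ones, whence
\[
1\leq\sum_{p\neq q}|\Theta_{pq}|^2\leq\sum_{p\neq q}\|\bar\rho(w_p^{-1}w_q)\eta\|^2.\qedhere
\]
\end{proof}

\subsection{A spectral gap.}

Let $\mathcal C$ be the commutant of $\pi(G_S)$. Let $E:\operatorname{End}H\to\mathcal C$ be the orthogonal projection for the Hilbert--Schmidt norm $\|\cdot\|_2$. It is the trace-preserving conditional expectation, and it is invariant under conjugation by $G_S$. For $y\in\mathbb C[F_k]$ put $X(y)=E(\rho_j(y))$; this does not depend on $j\in S$.

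\begin{Lm}\label{avg}
For large $r$ and all $v\in\mathcal C$ we have $\|(\bar\rho(y)-X(y))v\|_2\leq4c\,r^{-1/2}\,\|\rho_j(y)v\|_2$.
\end{Lm}
\begin{proof}
Let $G_S$ act on $\operatorname{End}H$ by conjugation. The vectors $\rho_j(y)v$, $j\in S$, have equal norms, and a Nielsen move fixes all but two of them. So it displaces their average by at most $4r^{-1}\|\rho_j(y)v\|_2$. The projection of the average to the fixed vectors is $X(y)v$. Apply Theorem \ref{KKN}.
\end{proof}

For a finite set $\mathcal W\subset F_k$ put
\[
h=\sum_{w\in\mathcal W}\Big(1-\frac{w+w^{-1}}2\Big),\qquad Z_{\mathcal W}=X(h)\geq0 .
\]

\begin{Lm}\label{gap}
If $r$ is large in terms of $|\mathcal W|$, then the spectrum of $Z_{\mathcal W}$ lies in $\{0\}\cup[1/2,\infty)$. The kernel of $Z_{\mathcal W}$ is fixed pointwise by $\rho_j(w)$ and $\lambda_j(w)$ for all $w\in\mathcal W$ and $j\in S$.
\end{Lm}
\begin{proof}
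Write $Z=Z_{\mathcal W}$ and $h_j=\rho_j(h)$. Fix $v\in\mathcal C$ and put $\langle Y\rangle=\tr(v^*Yv)$. This positive functional is invariant under conjugation by $G_S$.

For $w\in\mathcal W$ write $\rho_j(w)=1-q_j+\sqrt{-1}\,s_j$ with commuting self-adjoint $q_j,s_j$. Then $q_j\geq0$ and $s_j^2\leq2q_j$. For $i\neq j$, relation \eqref{R2} gives $\langle\rho_i(w)\rho_j(w)\rangle=\langle\rho_j(w)\rangle$. Taking real parts, we get
\[
\langle q_iq_j\rangle=\langle q_j\rangle+\langle s_is_j\rangle .
\]
Since $\langle(\sum_js_j)^2\rangle\geq0$, symmetry gives $\langle s_is_j\rangle\geq-2\langle q_j\rangle/(r-1)$. In the product $h_ih_j$, the terms that come from two different words are products of commuting positive operators. Hence $\langle h_ih_j\rangle\geq(1-\frac2{r-1})\langle h_j\rangle$, and so
\[
\|\bar\rho(h)v\|_2^2\geq(1-3/r)\langle h_j\rangle=(1-3/r)\langle Z\rangle .
\]
On the other hand, $h_j^2\leq2|\mathcal W|h_j$. By Lemma \ref{avg},
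\[
\|\bar\rho(h)v\|_2^2=\|Zv\|_2^2+\|(\bar\rho(h)-Z)v\|_2^2\leq\langle Z^2\rangle+32c^2|\mathcal W|\,r^{-1}\langle Z\rangle .
\]
Thus $\langle Z^2\rangle\geq\frac12\langle Z\rangle$ for large $r$. Taking for $v$ the spectral projections of $Z$, we obtain the first assertion.

If $v$ is the projection onto $\ker Z$, then $\langle h_j\rangle=\langle Z\rangle=0$. So each $\rho_j(w)$ fixes $\ker Z$ pointwise. This subspace is $G_S$-invariant, and $\lambda_j(w)$ is conjugate to $\rho_j(w)$ under $G_S$.
\end{proof}

\subsection{Constituents have bounded order.}

For disjoint sets $I,J\subset[n]$ let $U(I,J)$ be the group generated by $\lambda_j(F_I)$ and $\rho_j(F_I)$, $j\in J$. It is a quotient of $(F_I\times F_I)^J$. We call the elements of $I$ \emph{rows} and those of $J$ \emph{columns}. For a constituent $\beta$ of $\pi|_{U(I,J)}$, let $H_\beta$ be its isotypic component, and put
\[
N_\beta=\{w\in F_I:\ \beta(\lambda_j(w))=\beta(\rho_j(w))=1\text{ for all }j\in J\},\qquad K_\beta=F_I/N_\beta .
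\]
Put $M=M_0!$. This number depends only on $C$.

\begin{Prop}\label{bounded}
Fix $k$. If $n$ is sufficiently large and $|I|=k$, then $|K_\beta|\leq M$ for every $J$ and every constituent $\beta$ of $U(I,J)$.
\end{Prop}
\begin{proof}
By symmetry we may take $I=[k]$. Enlarging $J$ can only enlarge $K_\beta$, so we may take $J=S$. Suppose that there are counterexamples for a sequence $n\to\infty$. We consider the operators $X(w)$ as elements of the $C^*$-algebra $\mathcal Q=\prod_n\mathcal C_n/\bigoplus_n\mathcal C_n$ of bounded sequences modulo null sequences.

For $u,w\in F_k$, Lemma \ref{avg} and the Cauchy--Schwarz inequality bound the operator norm of
\[
E(\bar\rho(u)\bar\rho(w))-X(u)X(w)=E\big((\bar\rho(u)-X(u))(\bar\rho(w)-X(w))\big)
\]
by $16c^2/r$. Hence in $\mathcal Q$ we have
\[
X(u)X(w)=E(\bar\rho(u)\bar\rho(w))=E(\rho_i(u)\rho_j(w))\qquad(i\neq j).
\]
As in Lemma \ref{T}, it follows that the $X(w)$ are commuting projections in $\mathcal Q$. The function $w\mapsto X(w)$ is positive definite. So every point of the joint spectrum is the indicator of a subgroup $N\subset F_k$. Applying $E$ to Lemma \ref{entropy}, we get $\sum_{p\neq q}X(w_p^{-1}w_q)\geq1$ in $\mathcal Q$. Thus any $M_0$ cosets of $N$ include two equal ones, and $[F_k:N]<M_0$.

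There are finitely many subgroups $N\subset F_k$ of index less than $M_0$. Choose a finite generating set for each, and let $Z_N$ be the corresponding operator from Lemma \ref{gap}. Let $f\geq0$ be a continuous function with $f(0)=1$ that vanishes on $[1/2,\infty)$. At each point of the joint spectrum some $Z_N$ vanishes, so $\sum_Nf(Z_N)\geq1$ in $\mathcal Q$. Hence $\sum_Nf(Z_N)$ is invertible on $H$ for large $n$. By Lemma \ref{gap}, $f(Z_N)$ is the projection onto $\ker Z_N$. Therefore $H=\sum_N\ker Z_N$.

It follows that every constituent $\beta$ has a nonzero vector fixed by all $\lambda_j(N)$ and $\rho_j(N)$, $j\in S$, for one of these subgroups $N$. By irreducibility, $N_\beta$ contains the normal core of $N$. The core has index at most $M$, a contradiction.
\end{proof}

\subsection{Maximal constituents.}

Put $k_0=M^2+5M+2$. Let $n$ be so large that Proposition \ref{bounded} holds for all $k\leq k_0$. From now on all sets of rows have at most $k_0$ elements. Let $m\leq M$ be the largest order of a group $K_\beta$, over all such $(I,J)$ and all $\beta$. Call $\beta$ \emph{maximal} if $|K_\beta|=m$.

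Let $\beta$ be a constituent of $U(I,J)$, and let $I_0\subset I$, $J_0\subset J$. If $F_{I_0}$ maps onto $K_\beta$, then $U(I_0,J_0)$ and $U(I,J_0)$ have the same image under $\beta$. Since $\beta$ is a tensor product over the columns, its restriction to $U(I_0,J_0)$ is then a multiple of one constituent.

\begin{Lm}\label{max}
Let $\beta$ be a maximal constituent of $U(I,J)$, and let $I\subset I'$, $J\subset J'$, $I'\cap J'=\emptyset$. Then $H_\beta$ is a direct sum of isotypic components $H_{\beta'}$ of $U(I',J')$. For each of them $N_{\beta'}\cap F_I=N_\beta$, and the induced map $K_\beta\to K_{\beta'}$ is an isomorphism.
\end{Lm}
\begin{proof}
Suppose that the restriction of $\beta'$ contains $\beta$. Then $N_{\beta'}\cap F_I\subset N_\beta$, and so
\[
m\leq[F_I:N_{\beta'}\cap F_I]\leq|K_{\beta'}|\leq m .
\]
Equality holds throughout. Thus $F_I$ maps onto $K_{\beta'}$, and the restriction of $\beta'$ is a multiple of $\beta$.
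\end{proof}

Let $\beta$ be maximal, with $|I|\leq k_0-2$, and write $K=K_\beta$. For $i\notin I\cup J$ apply Lemma \ref{max} to $(I\cup\{i\},J)$. Each $\beta'$ assigns to $x_i$ a value $g\in K$ and is determined by $\beta$ and $g$. This gives a decomposition
\begin{equation}\label{dec}
H_\beta=\bigoplus_{g\in K}H_{i,g}.
\end{equation}

\begin{Lm}\label{ext}
\begin{itemize}
\item[\rm(a)] For any choice of $g_i\in K$, $i\notin I\cup J$, the space $\bigcap_iH_{i,g_i}$ is nonzero.
\item[\rm(b)] For $i\notin I\cup J$, every irreducible representation of $K$ is the $\rho_i$-factor of some maximal constituent of $U(I,J\cup\{i\})$ lying in $H_\beta$.
\end{itemize}
\end{Lm}
\begin{proof}
Lemma \ref{max} for $(I\cup\{i,i'\},J)$ shows that the projections of the decompositions \eqref{dec} for $i$ and $i'$ commute. Hence some joint component is nonzero. For $w\in F_I$, the move $\rho_i(w)$ commutes with $U(I\cup\{i'\},J)$, so it preserves $H_\beta$ and each $H_{i',g}$ with $i'\neq i$. By \eqref{R1} it maps $H_{i,g}$ onto $H_{i,g\bar w^{-1}}$, where $\bar w$ is the image of $w$ in $K$. This proves (a).

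By Lemma \ref{max} for $(I,J\cup\{i\})$, the group $\rho_i(F_I)$ acts on $H_\beta$ through $K$. It permutes the summands of \eqref{dec} simply transitively, so it acts by a multiple of the regular representation. This proves (b).
\end{proof}

\begin{Prop}\label{vector}
There are a finite group $\widehat K$, of order bounded in terms of $C$, and a generating tuple $b\in\widehat K^n$ with at most $k_0$ entries different from $1$, such that $W(b)\neq0$.
\end{Prop}
\begin{proof}
Take a maximal constituent, with group $K$. At most $M$ of its rows generate $K$, and at most $M$ of its columns already determine the subgroup $N_\beta$. Restricting, we may assume that it has at most $M$ rows and $M$ columns. Using Lemma \ref{ext}(a), add for each row a new row with the same value in $K$. Using Lemma \ref{ext}(b) repeatedly, add columns until every irreducible representation of $K$ is the $\rho$-factor in at least $M+2$ of them.

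We obtain a maximal constituent $\beta$ of some $U(I,J)$, where $B=I\cup J$ has at most $M^2+5M$ elements. It has the following property:
\begin{quote}
$(*)$ after deleting any one row and any $M+1$ columns, $\beta$ restricts to a multiple of a maximal constituent.
\end{quote}
By Lemma \ref{ext}(a) there is a nonzero vector $v\in\bigcap_{i\notin B}H_{i,1}$. We claim that
\begin{equation}\label{normal}
\rho_j(u^{-1}x_iu)v=\lambda_j(u^{-1}x_iu)v=v
\end{equation}
for all $j\in[n]$, $i\notin B\cup\{j\}$ and $u\in F_{B\setminus\{j\}}$.

First let $u$ have length at most $M$, and let $I_u$ be the set of its letters. Put
\[
I_1=(I\setminus\{j\})\cup\{i\},\qquad J_1=J\setminus(I_u\cup\{j\}).
\]
By $(*)$ and the choice of $v$, the vector $v$ lies in $H_{\beta_1}$ for a maximal constituent $\beta_1$ of $U(I_1,J_1)$ with $x_i\in N_{\beta_1}$. Apply Lemma \ref{max} to the rows $I_1\cup I_u$ and the columns $J_1\cup\{j\}$. We find that $v$ lies in a sum of components $H_{\beta'}$ with $x_i\in N_{\beta'}$. Each $N_{\beta'}$ is normal in $F_{I_1\cup I_u}$, which gives \eqref{normal}.

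For general $u$, decompose $v$ along the isotypic components of $U((B\setminus\{j\})\cup\{i\},\{j\})$. The components of $v$ also satisfy \eqref{normal} for words of length at most $M$. On each of them the rows act through a group of order at most $M$, in which $u$ has the same image as some word of length at most $M$ in $F_{B\setminus\{j\}}$. This proves the claim.

Let $R$ be the intersection of all normal subgroups of index at most $M$ in $F_B$. The order of $\widehat K=F_B/R$ is bounded in terms of $M$. Let $b:F_n\to\widehat K$ be the quotient map on $F_B$, with $b_i=1$ for $i\notin B$. The elements of $\ker b$ that omit $j$ form a group generated by the words $u^{-1}x_iu$ from \eqref{normal} and by $R\cap F_{B\setminus\{j\}}$.

For every constituent $\beta'$ of $U(B\setminus\{j\},\{j\})$, the preimage of $N_{\beta'}$ under the retraction $F_B\to F_{B\setminus\{j\}}$ has index at most $M$, so it contains $R$. Hence $\lambda_j$ and $\rho_j$ send $R\cap F_{B\setminus\{j\}}$ to the identity operator. Therefore $v\in W(b)$.
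\end{proof}

\section{Realizations of the irreducible representations}\label{s:real}

In this section we consider pairs whose order is at most some fixed bound, and $n$ is large in terms of that bound.

\subsection{Intertwining operators.}

Let $(K,\omega)$ and $(K',\omega')$ be pairs. Call a subgroup $L\subset K'\times K$ \emph{compatible} if $\omega'(g')=\omega(g)$ for all $(g',g)\in L$. Let $\Phi_L:\ell^2(K^n)\to\ell^2(K'^{\,n})$ be the operator whose $(b',b)$ entry is $1$ if all $(b'_i,b_i)$ lie in $L$, and $0$ otherwise.

\begin{Lm}\label{inter}
The operators $\Phi_L$, with $L$ compatible, span the space of $G_n$-intertwiners from $\Pi^{(n)}_{K,\omega}$ to $\Pi^{(n)}_{K',\omega'}$. If $|K'|\leq|K|$, then either $L$ is the graph of an isomorphism of pairs, or $\Phi_L$ factors through some $\Pi^{(n)}_{Q,\omega_Q}$ with $|Q|<|K|$.
\end{Lm}
\begin{proof}
By Lemma \ref{trans}, the orbits of $G_n$ on $(K'\times K)^n$ are the sets of generating tuples of the subgroups $L$. If $L$ is compatible, then by \eqref{Pi} the intertwining condition on its orbit says that the matrix is constant there. Otherwise, take a tuple in the orbit whose $j$-th entry is trivial. It is fixed by every $\gamma_j(w)$, and $\delta(\gamma_j(w))=w$, so the condition forces the matrix to vanish on the orbit. Subgroups of compatible subgroups are compatible, and M\"obius inversion gives the first assertion.

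By Goursat's lemma, $L$ is the fibre product of a subgroup of $K'$ and a subgroup of $K$ over a common quotient $Q$. By compatibility, $\omega$ and $\omega'$ descend to the same character $\omega_Q$. Then $\Phi_L$ is the product of the two operators defined by the graphs of the quotient maps. If $|Q|=|K|\geq|K'|$, then $L$ is the graph of an isomorphism.
\end{proof}

\subsection{The representations $\pi^{(n)}_{K,\omega,\vartheta}$.}

Let $H^{\rm old}\subset\ell^2(K^n)$ be the sum of the images of all intertwiners from the representations $\Pi^{(n)}_{Q,\omega_Q}$ with $|Q|<|K|$. It is a sum of isotypic components. By Lemma \ref{inter} it has dimension $O((|K|-1)^n)$. Let $H^{\rm new}$ be its orthogonal complement. For an irreducible representation $\vartheta$ of $\Aut(K,\omega)$ put
\[
\pi^{(n)}_{K,\omega,\vartheta}=\operatorname{Hom}_{\Aut(K,\omega)}(\vartheta,H^{\rm new}).
\]

Let $\phi\in G_k$ and $1\neq\alpha\in\Aut(K,\omega)$. A nonzero diagonal entry of $\alpha\,\Pi^{(n)}_{K,\omega}(\phi)$ at $b$ requires $\alpha(b_i)=b_i$ for all $i>k$. So this operator has trace $o(|K|^n)$. The orthogonality relations for $\Aut(K,\omega)$ now give \eqref{asym}. In particular, $\pi^{(n)}_{K,\omega,\vartheta}\neq0$ for large $n$.

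An intertwiner that factors through a smaller group vanishes on $H^{\rm new}$. By Lemma \ref{inter}, the commutant of $G_n$ in $H^{\rm new}$ is therefore spanned by $\Aut(K,\omega)$. So the $\pi^{(n)}_{K,\omega,\vartheta}$ are irreducible, and they are inequivalent for different $\vartheta$. The same lemma shows that they do not occur in $\Pi^{(n)}_{K',\omega'}$ if $|K'|\leq|K|$ and the two pairs are not isomorphic. Thus nonisomorphic triples give inequivalent representations.

\subsection{Completion of the proofs.}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\pi$ be irreducible, of dimension at most $C^n$, with $n$ large. By Proposition \ref{vector} and Corollary \ref{embed}, $\pi$ is contained in some $\Pi^{(n)}_{K,\omega}$, with $|K|$ bounded in terms of $C$. Choose $|K|$ as small as possible. Then $\pi$ occurs in $H^{\rm new}$, so it is one of the $\pi^{(n)}_{K,\omega,\vartheta}$. Only finitely many triples are involved, and \eqref{asym} with $\phi=e$ forces $|K|\leq C$ for large $n$. Conversely, if $|K|\leq C$, then $\dim\pi^{(n)}_{K,\omega,\vartheta}\leq|K|^n\leq C^n$.
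\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}{\rm(c)}]
Suppose that $\chi_{K,\omega}=\chi_{K',\omega'}$ on $G_\infty$. The value at $\rho_1(x_2)$ gives $|K|=|K'|$. So $\Pi^{(n)}_{K,\omega}$ and $\Pi^{(n)}_{K',\omega'}$ have the same character on $G_n$ and are equivalent. In particular the $\pi^{(n)}_{K,\omega,\vartheta}$ occur in $\Pi^{(n)}_{K',\omega'}$. Hence the pairs are isomorphic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main3}]
(a) Let $R$ be the intersection of all normal subgroups of index at most $\max(C,3)$ in $F_n$. Let $R^2$ be the subgroup generated by the squares of its elements. It is characteristic and has finite index in $F_n$.

Suppose that $\phi\in A_n$ acts trivially on $F_n/R^2$. Then $\det\phi\equiv1\pmod3$, so $\phi\in G_n$. Also $\phi b=b$ for all $b\in K^n$ with $|K|\leq C$. The Fox derivatives with values in $\mathbb F_2[F_n/R[F_n,F_n]]$ are additive on $R$, so they vanish on $R^2$. Over this ring the Jacobian of $\phi$ is therefore the identity matrix. Hence $\delta(\phi)$ lies in the image of $R$, and $\omega(b(\delta(\phi)))=1$. Thus $\Pi^{(n)}_{K,\omega}(\phi)=1$ whenever $|K|\leq C$.

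If $[A_n:\Lambda]\leq C^n$, apply Theorem \ref{main2} to the constituents of $G_n$ in $\ell^2(A_n/\Lambda)$. We find that $\phi$ acts trivially on $A_n/\Lambda$. So $\Lambda$ contains the kernel of $A_n\to\Aut(F_n/R^2)$.

(b) For $C=2$ there are three triples. The trivial group gives the trivial representation. For $K=\mathbb Z/2$ and $\omega=1$, the space $H^{\rm old}$ is spanned by the basis vector of the trivial tuple and by $\sum_be_b$. For $\omega\neq1$ it is spanned by the first of these vectors. The two nontrivial representations thus have dimensions $2^n-2$ and $2^n-1$.

A nontrivial permutation representation contains the trivial representation and a nontrivial one, so its degree is at least $2^n-1$. This degree is attained on the nonzero vectors of $(\mathbb Z/2)^n$.
\end{proof}

\section{Notations}\label{s:not}

\noindent $A_n=\Aut(F_n)$ and $G_n=\SAut(F_n)$; their unions are $A_\infty$ and $G_\infty$.

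\noindent $\lambda_j(w)$, $\rho_j(w)$, $\gamma_j(w)$ send $x_j$ to $w^{-1}x_j$, $x_jw$, $w^{-1}x_jw$ respectively.

\noindent $\delta$ is the crossed homomorphism defined by the Fox Jacobian (Section \ref{s:prel}).

\noindent $\Pi^{(n)}_{K,\omega}$ and $\chi_{K,\omega}$ are defined in \eqref{Pi} and \eqref{chi}.

\noindent $W(b)$ is the space fixed by the moves whose words lie in $\ker b$ (Section \ref{s:fixed}).

\noindent $V_b$ and $\Omega$ are the operators of Proposition \ref{transport}.

\noindent $T_w$ is the weak limit of $\pi(\rho_j(w))$ (Lemma \ref{T}).

\noindent $X(y)$ is the expectation of $\rho_j(y)$ onto the commutant of $G_S$ (Section \ref{s:exp}).

\noindent $U(I,J)$ is the group of moves with rows $I$ and columns $J$; $H_\beta$, $N_\beta$, $K_\beta$ are attached to its constituent $\beta$ (Section \ref{s:exp}).

\noindent $\pi^{(n)}_{K,\omega,\vartheta}$ is the irreducible representation constructed in Section \ref{s:real}.

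\end{document}
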